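\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Invariant measure and quenched limit theorems for stable-like
Markov chains in a random environment of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Markov chain on $\ZZ^d$ that jumps from $x$ to $x+y$ with
probability $\omega_x(y)$, where the laws $\omega_x$ are i.i.d.\ and
comparable to $(1+|y|)^{-d-\alpha}$. No symmetry, reversibility or
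smallness of the disorder is assumed.

If $\alpha<2d/3$, then the environment seen from the chain has an
invariant measure equivalent to the static law. Its density and the
reciprocal of its density have all moments.

If, in addition, $\alpha<2$ and the tails of $\omega_0$ have a scaling
limit, then the chain satisfies a quenched invariance principle with an
$\alpha$-stable limit. For $d\geq3$ this covers every index
$\alpha\in(0,2)$. For $2<\alpha<2d/3$ the limit is a non-degenerate
Brownian motion.
\end{abstract}

\section{Introduction}

Consider a random walk on $\ZZ^d$ whose jump law is asymptotic to
$c|y|^{-d-\alpha}$, with $\alpha\in(0,2)$. Such a walk is called a
\emph{L\'evy flight}. After centering and division by $n^{1/\alpha}$ it
converges to an $\alpha$-stable L\'evy process. In this paper the jump
law depends on the current position and is chosen at random, once and
for all, at every site. We ask whether the stable limit survives.

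Fix $d\geq1$, $\alpha>0$ and $\Lambda\geq1$, and put
$\mu(y):=(1+|y|)^{-d-\alpha}$. An \emph{environment} is a family
$\omega=\{\omega_x\}_{x\in\ZZ^d}$ of probability measures on $\ZZ^d$
satisfying
\begin{description}
\item[(C1)] $\Lambda^{-1}\mu(y)\leq\omega_x(y)\leq\Lambda\mu(y)$ for all
$x,y\in\ZZ^d$.
\end{description}
Let $\PP$ be a law on environments under which the $\omega_x$ are
i.i.d., and let $\EE$ be its expectation. The \emph{stable-like chain}
$\{X_n\}_{n\geq0}$ in the environment $\omega$ is given by
\[
P^x_\omega(X_0=x)=1,\qquad
P^x_\omega(X_{n+1}=z+y\mid X_n=z)=\omega_z(y).
\]
With $(\theta_x\omega)_z:=\omega_{x+z}$, the process
$\bar\omega_n:=\theta_{X_n}\omega$ is again a Markov chain, called the
\emph{environment chain}. For the stable limit we also need
\begin{description}
\item[(C2)] for $\PP$-a.e.\ $\omega$, the measures
$r^{\alpha}\sum_y\omega_0(y)\delta_{y/r}$ converge vaguely on
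$\R^d\setminus\{0\}$, as $r\to\infty$, to a measure $\nu_\omega$.
\end{description}

Here is the basic example. Let $c_\mu:=1/\sum_y\mu(y)$, let
$\varepsilon\in(0,1)$, and let $\{p_x\}_{x\in\ZZ^d}$ be arbitrary
i.i.d.\ probability measures on a fixed finite subset of $\ZZ^d$. Then
\begin{equation}\label{example}
\omega_x:=\varepsilon c_\mu\mu+(1-\varepsilon)p_x
\end{equation}
satisfies (C1) and (C2). This is a L\'evy flight in a quenched random
force field. The field may be as strong as we like. For instance, $p_x$
may be a point mass at a random neighbour of the origin while
$\varepsilon$ is tiny.

Our main results are the following.

\begin{theorem}\label{tm1}
Assume \emph{(C1)} and $\alpha<2d/3$. Then the environment chain has a
unique invariant probability measure $Q\ll\PP$. It is ergodic, and
$\rho:=dQ/d\PP$ satisfies
\[
\EE[\rho^p]+\EE[\rho^{-p}]<\infty\qquad\text{for all }p\geq1 .
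\]
Moreover, for $\PP$-a.e.\ $\omega$ the chain $\{X_n\}_{n\geq0}$ is
transient and, if $\alpha>1$,
\[
\frac{X_n}{n}\longrightarrow v:=\int\sum_yy\,\omega_0(y)\,Q(d\omega)
\qquad P^0_\omega\text{-a.s.}
\]
\end{theorem}

Put $v_n:=0$ if $\alpha<1$, put
$v_n:=\int\sum_{|y|\leq n}y\,\omega_0(y)\,Q(d\omega)$ if $\alpha=1$, and
put $v_n:=v$ if $\alpha>1$.

\begin{theorem}\label{tm2}
Assume \emph{(C1)}, \emph{(C2)}, $\alpha<2$ and $\alpha<2d/3$. Then, for
$\PP$-a.e.\ $\omega$, the processes
\[
\big\{n^{-1/\alpha}(X_{\lfloor nt\rfloor}-ntv_n)\big\}_{t\geq0}
\]
converge in distribution under $P^0_\omega$, in the Skorohod topology,
to an $\alpha$-stable L\'evy process. The law of the limit does not
depend on $\omega$, and its L\'evy measure is
$\nu:=\int\nu_\omega\,Q(d\omega)$.
\end{theorem}

\begin{corollary}\label{cor}
Let $d\geq3$ and $\alpha\in(0,2)$, and let the environment be given by
\eqref{example}. Then there is $v\in\R^d$ such that, for $\PP$-a.e.\
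$\omega$, the processes $n^{-1/\alpha}(X_{\lfloor nt\rfloor}-ntv)$
converge to the rotationally invariant stable process with L\'evy
measure $\varepsilon c_\mu|y|^{-d-\alpha}dy$. Thus the force field,
whatever its strength, affects the limit only through the velocity.
\end{corollary}

The problem goes back to Fogedby \cite{Fog}. From a one-loop
renormalization group calculation he predicted that a weak random force
field is irrelevant for a L\'evy flight when $d>2\alpha-2$.
Corollary~\ref{cor} proves this for the lattice model in all dimensions
$d\geq3$, and without the assumption that the field is weak.

The rigorous results known to us for heavy-tailed jumps in a static
random environment rely on additional structure. Chen, Kumagai and Wang
\cite{CKW} treat reversible chains. Chen, Chen, Kumagai and Wang
\cite{CCKW} treat balanced chains, which have no local drift.

For nearest-neighbour walks, invariance principles or invariant measures
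are known in balanced \cite{Law}, doubly stochastic \cite{KT}, Dirichlet
\cite{Sab} and certain ballistic \cite{BCR} environments. They are also
known when enough coordinates perform a simple random walk \cite{BSZ}.
The renormalization arguments of \cite{BK,SZ,BB} need weak disorder and
a symmetry of its law. Arguments based on cut times, as in \cite{BSZ},
use the fact that two independent trajectories can avoid each other. For
$\alpha$-stable trajectories this requires $d>2\alpha$. Our results
include the range $3\alpha/2<d\leq2\alpha$, and hence $d=3$ with
$\alpha\in[3/2,2)$.

The plan of the proof of Theorem~\ref{tm2} comes from the periodic case,
treated by Franke \cite{Fra} for processes and by Sandri\'c \cite{San}
for chains on the line with symmetric jumps. These authors project onto
the torus and average the semimartingale characteristics against the
invariant law of the projection. The averaged tail is then the L\'evy
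measure of the limit. We replace the torus by the space of environments.
This creates two difficulties. There is no Doeblin condition to provide
an invariant law, and the sum of the local drifts has to be shown to
fluctuate by less than $n^{1/\alpha}$.

We overcome both with one estimate. In time $n$ the chain makes a jump
that is uniform on a ball $B$ of radius almost $n^{1/\alpha}$. After
such a jump, the averaged probability of visiting any given site within
$n$ steps is at most of order $n/|B|$. On the other hand, the influences
of the individual sites on the quenched expectations we need add up to
about $\sqrt n$, in \emph{every} environment. The decision tree
inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} bounds
the variance by the product of these two quantities. The product is
small when $d/\alpha>3/2$.

The $\sqrt n$ bound is an analogue, for Markov chains, of the bound on
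influences of monotone decision trees in \cite{OS}. Its entropy form is
close in spirit to \cite{BDKY}. We pass from covariances to higher
moments as in \cite{Cha}.

Section 2 contains auxiliary results. Theorems \ref{tm1} and \ref{tm2}
are proved in Sections 3 and 4. Section 5 treats jumps of finite
variance.

We use the following notation. The norm of $L^p(\PP)$ is $\|\cdot\|_p$.
Constants $c$ and $C$ depend only on $d,\alpha,\Lambda$ and on auxiliary
exponents, and $C_p$ may also depend on $p$. For a function $u$ on
$\ZZ^d$ we write $P_\omega u(z):=\sum_y\omega_z(y)u(z+y)$. The
transition operator of the environment chain is
$\Pi f(\omega):=\sum_y\omega_0(y)f(\theta_y\omega)$. Its adjoint with
respect to $\PP$ is
$\Pi^*f(\omega)=\sum_x\omega_x(-x)f(\theta_x\omega)$.

\section{Preliminary and auxiliary results}

By stationarity of $\PP$,
\begin{equation}\label{mt}
\sum_x\EE P^x_\omega(X_k=z)=\sum_x\EE P^0_\omega(X_k=z-x)=1
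\end{equation}
for all $k$ and $z$.

For $L\geq1$ let $B:=\{y\in\ZZ^d:|y|\leq L\}$ and
$Uf(\omega):=|B|^{-1}\sum_{x\in B}f(\theta_x\omega)$. By (C1) there is
$c_0=c_0(d,\alpha,\Lambda)\in(0,1/2]$ such that
\begin{equation}\label{split}
\omega_x=q\,\frac{1_B}{|B|}+(1-q)\tilde\omega_x,\qquad q:=c_0L^{-\alpha},
\end{equation}
where $\tilde\omega_x$ is a probability measure with
$\tilde\omega_x\leq2\Lambda\mu$. So we may generate each step by tossing
a coin with success probability $q$. On success the jump is uniform on
$B$, and otherwise it is drawn from $\tilde\omega$. Let $\tau\geq1$ be
the index of the first success. Its law is geometric and does not depend
on $\omega$.

\begin{proposition}\label{trans}
If $\alpha<d$, then the chain is transient for $\PP$-a.e.\ $\omega$.
This holds for every stationary law on environments satisfying
\emph{(C1)}.
\end{proposition}

\begin{proof}
For $j\leq n$, conditioning on $X_{j-1}$ gives
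\[
P^0_\omega(\tau=j,\,X_n=0)\leq
\frac{q(1-q)^{j-1}}{|B|}\sum_xP^x_\omega(X_{n-j}=0).
\]
By \eqref{mt}, $\EE P^0_\omega(X_n=0)\leq(1-q)^n+|B|^{-1}$. Take
$L=n^\beta$ with $1/d<\beta<1/\alpha$. Then the right side is summable
in $n$, and the claim follows by irreducibility.
\end{proof}

We shall need a crude bound that holds in every environment.

\begin{lemma}\label{crude}
There is $A=A(d,\alpha)$ with the following property. If $\omega$ is any
family of probability measures with $\omega_x\leq2\Lambda\mu$, then
$P^x_\omega(X_k=z)\leq C(k+1)^A\mu(z-x)$ for all $x,z$ and $k$.
\end{lemma}

\begin{proof}
We may take $z=0$ and $k\geq1$. Let $r_k$ be the supremum of
$\sum_xP^x_\omega(X_j=0)$ over $j\leq k$ and over all such $\omega$. It
is finite because $\mu$ is summable. A path from $x$ to $0$ with
$1\leq j\leq k$ steps has a step of length at least $|x|/k$. Summing
over the time of this step and over its endpoint, we get
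\[
P^x_\omega(X_j=0)\leq2\Lambda k(1+|x|/k)^{-d-\alpha}r_k
\leq2\Lambda k^{1+d+\alpha}\mu(x)\,r_k .
\]
Use this for $|x|>R$ and the trivial bound for $|x|\leq R$, where
$R\geq1$. This gives $r_k\leq CR^d+Ck^{1+d+\alpha}R^{-\alpha}r_k$. Choose
$R$ so that the last term is $r_k/2$. Then $r_k$ grows at most
polynomially, and the display above yields the claim.
\end{proof}

For an integer $n\geq2$ put $\lambda:=1-1/n$. Let $T=T_n$ be independent
of everything else, with $P(T\geq k)=\lambda^k$ for $k\geq0$. Put
\[
G(x,z):=\sum_{k\geq0}\lambda^kP^x_\omega(X_k=z),
\qquad\text{so that}\qquad\sum_zG(x,z)=n .
\]
A \emph{path functional} is a measurable function of the finite sequence
$(X_k,\omega_{X_k})_{0\leq k\leq T}$. Let $\omega^z$ denote $\omega$
with $\omega_z$ replaced by an independent copy.

The next lemma is the two-function inequality of \cite{OSSS}, combined
with \eqref{mt}. We include its proof.

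\begin{lemma}\label{osss}
Let $F$ be a path functional such that $|F|\leq R$ and
$\sum_xE^x_\omega|F|$ is bounded in $\omega$. Then, for every bounded
measurable $\psi$,
\[
\Big|\Cov\Big(\sum_xE^x_\omega F,\ \psi\Big)\Big|
\leq nR\sum_z\EE|\psi(\omega)-\psi(\omega^z)| .
\]
\end{lemma}

\begin{proof}
Fix $x$. Realize the chain started at $x$ as a function of $\omega$ and
of an independent sequence of uniform variables. Condition on these
variables and on $T$. Let $z_1,\dots,z_J$ be the distinct sites visited
up to time $T$, in order of appearance. The event $\{i\leq J\}$ and the
site $z_i$ are determined by $\omega_{z_1},\dots,\omega_{z_{i-1}}$, and
$F$ is determined by $\omega_{z_1},\dots,\omega_{z_J}$.

Let $\omega'$ be an independent copy of $\omega$. Let $\omega^{(i)}$
agree with $\omega'$ on $\{z_1,\dots,z_i\}$ and with $\omega$ elsewhere.
Given $\omega_{z_1},\dots,\omega_{z_J}$, the field $\omega^{(J)}$ has law
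$\PP$. Hence
\[
|\Cov(F,\psi)|=\big|\EE\big[F\,(\psi(\omega^{(0)})-\psi(\omega^{(J)}))\big]\big|
\leq R\sum_{i\geq1}\EE\big[|\psi(\omega^{(i-1)})-\psi(\omega^{(i)})|;\,i\leq J\big].
\]
Given $\omega_{z_1},\dots,\omega_{z_{i-1}}$, on the event
$\{i\leq J,\ z_i=z\}$, the pair $(\omega^{(i-1)},\omega^{(i)})$ has the
law of $(\omega,\omega^z)$. Removing the conditioning, we obtain
\[
|\Cov(E^x_\omega F,\psi)|\leq R\sum_z
\EE P^x_\omega(z\in\{X_0,\dots,X_T\})\;\EE|\psi(\omega)-\psi(\omega^z)| .
\]
Now sum over $x$ and note that $\sum_x\EE G(x,z)=n$ by \eqref{mt}.
\end{proof}

\begin{lemma}\label{moments}
Let $F$ be as in Lemma \ref{osss}, and let
$\phi=|B|^{-1}\sum_xE^x_\omega F+e$, where $e$ is a bounded measurable
function of $\omega$. Suppose that $I_z$, $z\in\ZZ^d$, are measurable
functions such that $|\phi(\omega')-\phi(\omega)|\leq I_z(\omega)$
whenever the environments $\omega$ and $\omega'$ differ only at $z$. Put
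$I:=\sum_zI_z$. Then, for every integer $j\geq1$,
\[
\|\phi-\EE\phi\|_{2j}\leq2\Big(\frac{jnR}{|B|}\,\|I\|_j\Big)^{1/2}+2\|e\|_{2j}.
\]
\end{lemma}

\begin{proof}
Let $\zeta:=\phi-\EE\phi$ and $\psi:=\zeta^{2j-1}$. We have
\[
|a^{2j-1}-b^{2j-1}|\leq2j|a-b|(a^{2j-2}+b^{2j-2}),
\]
and the pair $(\omega,\omega^z)$ is exchangeable. Therefore
\[
\sum_z\EE|\psi(\omega)-\psi(\omega^z)|\leq4j\,\EE[\zeta^{2j-2}I]
\leq4j\|\zeta\|_{2j}^{2j-2}\|I\|_j .
\]
Since $\EE\zeta^{2j}=\Cov(\phi,\psi)$, Lemma \ref{osss} and H\"older's
inequality give
\[
\|\zeta\|_{2j}^2\leq\frac{4jnR}{|B|}\|I\|_j+2\|e\|_{2j}\|\zeta\|_{2j}.
\]
The claim follows.
\end{proof}

The last lemma of this section computes the influence of a single site.
The point is that the bound involves only the original environment.

\begin{lemma}\label{infl}
Let $f$ be a bounded measurable function, and put
\[
u_\omega(x):=E^x_\omega\sum_{k=0}^Tf(X_k,\omega_{X_k}),\qquad
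D(z):=\sum_y\omega_z(y)\,|u_\omega(z+y)-P_\omega u_\omega(z)| .
\]
If the environments $\omega$ and $\omega'$ differ only at $z$, then
\[
|u_{\omega'}(x)-u_\omega(x)|\leq\Lambda^4G(x,z)
\big(|f(z,\omega_z')-f(z,\omega_z)|+\lambda D(z)\big).
\]
\end{lemma}

\begin{proof}
Let $G'$ be the Green function of $\omega'$. Subtracting the equation
$u_\omega=f+\lambda P_\omega u_\omega$ from its counterpart for
$\omega'$ gives
\[
u_{\omega'}(x)-u_\omega(x)=G'(x,z)\Big(f(z,\omega'_z)-f(z,\omega_z)
+\lambda\sum_y(\omega_z'-\omega_z)(y)\,u_\omega(z+y)\Big).
\]
We may subtract the constant $P_\omega u_\omega(z)$ from $u_\omega$ in
the sum. Since $|\omega'_z-\omega_z|\leq\Lambda^2\omega_z$, the sum is at
most $\Lambda^2D(z)$ in absolute value.

Next, $a(x):=P^x_\omega(z\in\{X_0,\dots,X_T\})$ does not depend on
$\omega_z$, and
\[
G(x,z)=\frac{a(x)}{\sum_y\omega_z(y)(1-\lambda a(z+y))}.
\]
The same formula holds for $G'$ with $\omega'_z$ in place of $\omega_z$.
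As $\omega_z'\geq\Lambda^{-2}\omega_z$, we get
$G'(x,z)\leq\Lambda^2G(x,z)$.
\end{proof}

\section{Proof of Theorem \ref{tm1}}

From now on $\alpha<2d/3$. Fix $s\in(0,1/10)$ such that
$(1-4s)d/\alpha\geq3/2+5s$. Given $n\geq2$, we use \eqref{split} with
$L:=n^{(1-4s)/\alpha}$, and we put $k_0:=n^{1-3s}$. Then
\begin{equation}\label{scales}
|B|\geq cn^{3/2+5s},\qquad q=c_0n^{4s-1},\qquad qk_0=c_0n^s .
\end{equation}
For $m\geq2$ define
\[
\rho_m(\omega):=\sum_xP^x_\omega(X_{T_m}=0).
\]
This function is bounded by Lemma \ref{crude} and has mean $1$ by
\eqref{mt}. With $\lambda_m:=1-1/m$, it satisfies
\begin{equation}\label{rhoeq}
\rho_m=\frac1m+\lambda_m\Pi^*\rho_m .
\end{equation}

\begin{proposition}\label{box}
For $m\in\{n,2n\}$ and all $p\geq1$ we have
$\|U\rho_m-1\|_p\leq C_pn^{-2s}$.
\end{proposition}

\begin{proof}
In this proof $T$, $\lambda$ and $G$ refer to the parameter $m$. Put
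$h(x):=P^x_\omega(X_T\in B)$ and
\[
\phi:=U\rho_m=|B|^{-1}\sum_xh(x).
\]
The function $h$ is the function $u_\omega$ of Lemma \ref{infl} for
$f(x,\omega_x)=m^{-1}1_B(x)$. Hence Lemma \ref{moments} applies with
$F=1_B(X_T)$, $R=1$, $e=0$ and
\[
I=\frac{\Lambda^4}{|B|}\sum_{x,z}\lambda G(x,z)D(z).
\]
We claim that, in every environment,
\begin{equation}\label{Ibound}
I\leq Cn^{1/2+s}(1+\phi).
\end{equation}

Let $\eta(t):=t\log(1/t)$ on $[0,1]$, and let
$\Ent:=\eta(P_\omega h)-P_\omega(\eta\circ h)\geq0$. Apply Pinsker's
inequality to the probability measures
$\omega_z(\cdot)h(z+\cdot)/P_\omega h(z)$ and $\omega_z$. It gives
\[
D(z)^2\leq2P_\omega h(z)\Ent(z).
\]
Since $h=(1-\lambda)1_B+\lambda P_\omega h$ and $\eta$ is concave,
\[
\eta\circ h\geq\lambda\eta(P_\omega h)
=\lambda P_\omega(\eta\circ h)+\lambda\Ent .
\]
Iterating, we get $\lambda\sum_zG(x,z)\Ent(z)\leq\eta(h(x))$. We also
have
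\[
\lambda\sum_zG(x,z)P_\omega h(z)=E^x_\omega[T;X_T\in B].
\]
The Cauchy--Schwarz inequality now yields
\begin{equation}\label{CS}
I\leq\frac{C}{|B|}\Big(\sum_xE^x_\omega[T;X_T\in B]\Big)^{1/2}
\Big(\sum_x\eta(h(x))\Big)^{1/2}.
\end{equation}

Consider the first sum. The event $\{T\leq n^{1+s}\}$ contributes at
most $n^{1+s}|B|\phi$. By Lemma \ref{crude}, its complement contributes
at most
\[
C|B|\sum_{k>n^{1+s}}(k+1)^{A+1}\lambda^k\leq C .
\]
For the second sum we use $\eta(t)\leq t\log(1/t')+t'$ with $t'=\mu(x)$.
This gives
\[
\sum_x\eta(h(x))\leq C+C\sum_xh(x)\log(1+|x|).
\]
By Lemma \ref{crude}, $h(x)\leq Cn^A|B|\mu(x)$ for $|x|\geq2L$. So, for
a large enough constant $A'$, the terms with $|x|>n^{A'}$ add up to at
most $C$. The remaining terms add up to at most $C|B|\phi\log n$.
Inserting these bounds in \eqref{CS} proves \eqref{Ibound}.

By Lemma \ref{moments}, \eqref{Ibound} and \eqref{scales},
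\[
\|\phi-1\|_{2j}^2\leq C_j\frac{n^{3/2+s}}{|B|}(1+\|\phi\|_j)
\leq C_jn^{-4s}(2+\|\phi-1\|_{2j}).
\]
Since $\phi$ is bounded, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm1}]
We first show that $\rho_n$ and $\rho_{2n}$ are close to a common
function. By \eqref{split}, $\Pi^*=qU+N$, where $N$ is the positive
operator with powers
\[
N^kf(\omega)=(1-q)^k\sum_xP^x_{\tilde\omega}(X_k=0)f(\theta_x\omega).
\]
By Lemma \ref{crude}, the norm of $N^k$ on $L^p(\PP)$ is at most
$C(1-q)^k(k+1)^A$ for every $1\leq p\leq\infty$. Put
\[
K:=q\sum_{k\geq0}N^k,\qquad K_m:=q\sum_{k\geq0}\lambda_m^kN^k,\qquad
\sigma:=K1 .
\]
The norm of $K$ on $L^p(\PP)$ is at most $Cn^A$.

Let $m\in\{n,2n\}$. Equation \eqref{rhoeq} can be rewritten as
\[
\rho_m=K_mf_m,\qquad f_m:=\frac1{mq}+\lambda_mU\rho_m .
\]
By Proposition \ref{box} and \eqref{scales}, $\|f_m-1\|_p\leq C_pn^{-2s}$
for all $p$. Now
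\[
|\rho_m-K_m1|\leq n^{-s}\sigma+K\big(|f_m-1|1_{\{|f_m-1|>n^{-s}\}}\big).
\]
For any $r\geq1$, the $L^p$ norm of the last term is at most
$Cn^An^{s(r-1)}\|f_m-1\|_{rp}^r$. For large $r$ this is at most $C_p/n$.
Next, split the series for $\sigma-K_m1$ at $k_0$ and use
$1-\lambda_m^k\leq k/n$. We get
\[
0\leq\sigma-K_m1\leq n^{-3s}\sigma+C\sum_{k>k_0}e^{-qk}(k+1)^A
\leq n^{-s}\sigma+C/n .
\]
Altogether,
\[
\|\rho_m-\sigma\|_p\leq2n^{-s}\|\sigma\|_p+C_p/n .
\]
For large $n$, the case $m=n$ gives $\|\sigma\|_p\leq2\|\rho_n\|_p+C_p$.
Consequently,
\[
\|\rho_{2n}-\rho_n\|_p\leq C_pn^{-s}(1+\|\rho_n\|_p).
\]

It follows that $\|\rho_n\|_p$ is bounded along the powers of $2$, and
then that $\rho_{2^i}$ converges in every $L^p(\PP)$, $p<\infty$. The
limit $\rho$ satisfies $\|\rho-\rho_n\|_p\leq C_pn^{-s}$ when $n$ is a
power of $2$. We have $\EE\rho=1$, and $\Pi^*\rho=\rho$ by
\eqref{rhoeq}. So $Q:=\rho\,\PP$ is invariant.

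For the negative moments, note that $\rho=\Pi^*\rho\geq qU\rho$. If $n$
is a power of $2$, then $\|U\rho-1\|_p\leq C_pn^{-s}$ by Proposition
\ref{box}. Hence, for every $p$,
\[
\PP\Big(\rho<\frac{c_0}{2n}\Big)\leq\PP\Big(U\rho<\frac12\Big)\leq C_pn^{-sp}.
\]
Thus $1/\rho$ has all moments. In particular, $Q$ and $\PP$ are
equivalent.

Ergodicity follows by Kozlov's argument \cite{Koz}. If $f$ is bounded
and $\Pi f=f$, then
\[
\int\sum_y\omega_0(y)\big(f(\theta_y\omega)-f(\omega)\big)^2\,Q(d\omega)=0 .
\]
So $f$ is shift invariant and therefore $\PP$-a.s.\ constant. By the
ergodic theorem, every invariant probability measure $Q'\ll\PP$ equals
$Q$.

Transience was shown in Proposition \ref{trans}. If $\alpha>1$, then the
local drift $b(\omega):=\sum_yy\,\omega_0(y)$ is bounded. The martingale
$X_n-\sum_{k<n}b(\bar\omega_k)$ has increments bounded in $L^p$ for some
$p>1$, so it is $o(n)$ a.s. The ergodic theorem gives $X_n/n\to v$.
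\end{proof}

\section{Proof of Theorem \ref{tm2}}

Let $\mathbf Q:=\int P^0_\omega\,Q(d\omega)$ be the joint law of the
environment and the chain, and write $\|\cdot\|_{Q,p}$ for the norm of
$L^p(\mathbf Q)$. Under $\mathbf Q$ the environment chain is stationary,
and $\Pi$ is a contraction of $L^p(Q)$. By Theorem \ref{tm1} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{change}
(\EE E^0_\omega|Y|^p)^{1/p}\leq C_p\|Y\|_{Q,2p},\qquad
\|f\|_{Q,p}\leq C_p\|f\|_{2p},
\end{equation}
for all random variables $Y$ and all functions $f$ of $\omega$.

Let $\mathcal G$ be the class of measurable functions $g$ of $\omega_0$
with $|g|\leq1$ and $\int g\,dQ=0$. For $g\in\mathcal G$ put
\[
S_k:=\sum_{j<k}g(\bar\omega_j),\qquad
u_n:=E^0_\omega S_{T_n+1}=\sum_{k\geq0}\lambda^k\Pi^kg .
\]
Then $|u_n|\leq n$, $\int u_n\,dQ=0$, and
\begin{equation}\label{res}
g=u_n-\Pi u_n+n^{-1}\Pi u_n .
\end{equation}
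Call $\gamma\in[1/2,1]$ \emph{admissible} if
$\|S_k\|_{Q,p}\leq C_pk^\gamma$ for all $p$, all $k$ and all
$g\in\mathcal G$. Clearly $\gamma=1$ is admissible.

\begin{lemma}\label{gain}
If $\gamma$ is admissible, then $\|u_n\|_{Q,p}\leq C_pn^{\gamma-s}$ for
all $p$, all $n\geq2$ and all $g\in\mathcal G$.
\end{lemma}

\begin{proof}
Write $S:=S_{T+1}$. Since $T$ is independent of the chain, admissibility
and \eqref{change} give
\begin{equation}\label{Smom}
(\EE E^0_\omega|S|^p)^{1/p}\leq C_pn^\gamma\qquad\text{for all }p .
\end{equation}

We first study $\phi:=Uu_n=|B|^{-1}\sum_{x\in B}E^x_\omega S$. Let
$R:=n^{\gamma+s}$ and $F:=1_B(X_0)S1_{\{|S|\leq R\}}$. Then $\phi$ has
the form required in Lemma \ref{moments}. By \eqref{Smom}, the remainder
$e$ satisfies
\[
\|e\|_p\leq R^{1-r}(C_{rp}n^{\gamma})^r\leq C_p
\]
for a large enough $r$.

To bound the influences, apply Lemma \ref{infl} to
$u_\omega(x)=E^x_\omega S$. Let $V(x)$ be the variance of $S$ under
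$P^x_\omega$. Conditioning on $\{T\geq1\}$ and on $X_1$ gives
\[
V\geq\lambda P_\omega V+\lambda\big(P_\omega(u_\omega^2)-(P_\omega u_\omega)^2\big)
\geq\lambda P_\omega V+\lambda D^2 .
\]
Hence $\lambda\sum_zG(x,z)D(z)^2\leq V(x)$. By Lemma \ref{infl} and the
Cauchy--Schwarz inequality, we may therefore choose the $I_z$ so that
\[
I\leq Cn+C\sqrt n\,|B|^{-1}\sum_{x\in B}V(x)^{1/2}.
\]
By \eqref{Smom} and $\gamma\geq1/2$, we have
$\|I\|_p\leq C_pn^{1/2+\gamma}$. Put $a:=\EE\phi$. Lemma \ref{moments},
\eqref{scales} and \eqref{change} now give
\begin{equation}\label{phiconc}
\|\phi-a\|_{Q,p}\leq C_p\Big(\frac{n^{3/2+2\gamma+s}}{|B|}\Big)^{1/2}+C_p
\leq C_pn^{\gamma-2s}.
\end{equation}

Next we remove the averaging over $B$. Split $S$ at the time $\tau$ of
the first uniform jump. By the Markov property and the lack of memory of
$T$,
\[
u_n=E^0_\omega S_{\tau\wedge(T+1)}
+E^0_\omega\big[\phi(\bar\omega_{\tau-1});\,\tau\leq T\big].
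\]
The number $\vartheta:=P(\tau\leq T)$ does not depend on $\omega$.
Therefore
\begin{align*}
\|u_n-\vartheta a\|_{Q,p}\leq{}&\Big\|\max_{j\leq k_0}|S_j|\Big\|_{Q,p}
+\Big\|\max_{j<k_0}|\phi(\bar\omega_j)-a|\Big\|_{Q,p}\\
&+\big\|(\tau+2n)1_{\{\tau>k_0\}}\big\|_{Q,p}.
\end{align*}
The last term is at most $C_p$ by \eqref{scales}. Take
$r\geq\max\{p,2/s\}$ and bound each maximum by the corresponding $\ell^r$
sum. By admissibility, stationarity and \eqref{phiconc}, the first two
terms are together at most
\[
C_rk_0^{1/r}(k_0^\gamma+n^{\gamma-2s})\leq C_rn^{\gamma-s}.
\]
Finally, $\int u_n\,dQ=0$, so
$|\vartheta a|\leq\|u_n-\vartheta a\|_{Q,1}$. This completes the proof.
\end{proof}

\begin{proposition}\label{fluct}
Every $\gamma\in(1/2,1]$ is admissible. Consequently, let $g_n$ be
measurable functions of $\omega_0$ with $|g_n|\leq1$, and let
$\gamma>1/2$ and $t>0$. Then, $\mathbf Q$-a.s.,
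\begin{equation}\label{as}
\max_{k\leq nt}\Big|\sum_{j<k}g_n(\bar\omega_j)-k\int g_n\,dQ\Big|=o(n^\gamma).
\end{equation}
\end{proposition}

\begin{proof}
Let $\gamma$ be admissible. By \eqref{res},
\[
E^0_\omega S_m=u_m-\Pi^mu_m+\frac1m\sum_{j=1}^m\Pi^ju_m .
\]
So Lemma \ref{gain} gives $\|E^0_\omega S_m\|_{Q,p}\leq C_pm^{\gamma-s}$.

Given $k\geq2$, let $m:=\lceil k^{1/(1+2s)}\rceil$. Cut $S_k$ into
$l\leq m^{2s}$ blocks of length $m$ and one shorter block. From each
full block subtract its conditional expectation given $\omega$ and the
past. Burkholder's inequality and stationarity give, for $p\geq2$,
\[
\|S_k\|_{Q,p}\leq C_p\big(\sqrt l\,m^\gamma+l\,m^{\gamma-s}+m^\gamma\big)
\leq C_pm^{\gamma+s}.
\]
Thus $\gamma':=(\gamma+s)/(1+2s)$ is admissible. Since
\[
\gamma'-\frac12=\frac{\gamma-1/2}{1+2s},
\]
iteration from $\gamma=1$ proves the first claim.

For the second claim, use an admissible exponent smaller than $\gamma$.
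The constants are uniform over $\mathcal G$, so \eqref{as} follows from
Markov's inequality with large $p$, a union bound over $k$, and the
Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm2}]
As in \cite{Fra,San}, we use \cite[Theorem VIII.2.17]{JS}. It says that
semimartingales started at $0$ converge in distribution to a L\'evy
process provided the following converge in probability to their
counterparts for that process:
\begin{itemize}
\item the first characteristics, locally uniformly in $t$;
\item the modified second characteristics, for each $t$;
\item the integrals of $f$ against the third characteristics, for each
$t$ and each $f$ in a fixed countable convergence-determining class of
bounded continuous functions vanishing near the origin.
\end{itemize}

Fix an odd, bounded and continuous function $\chi:\R^d\to\R^d$ that
equals the identity near $0$. For a function $f$ on $\R^d$ write
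$\langle f\rangle_n(\omega):=\sum_yf(n^{-1/\alpha}y)\omega_0(y)$. Under
$P^0_\omega$, the three quantities above for the process
$n^{-1/\alpha}(X_{\lfloor nt\rfloor}-ntv_n)$ are
\begin{align*}
\mathsf B^n_t&=\sum_{j<\lfloor nt\rfloor}\langle\chi\rangle_n(\bar\omega_j)
-tn^{1-1/\alpha}v_n,\\
\mathsf C^n_t&=\sum_{j<\lfloor nt\rfloor}
\big(\langle\chi\otimes\chi\rangle_n
-\langle\chi\rangle_n\otimes\langle\chi\rangle_n\big)(\bar\omega_j),\\
\mathsf N^n_t(f)&=\sum_{j<\lfloor nt\rfloor}\langle f\rangle_n(\bar\omega_j).
\end{align*}

Let $f$ be one of the test functions, or an entry of $\chi\otimes\chi$.
By (C1) and $\alpha<2$, the functions $n\langle f\rangle_n$ are
uniformly bounded. Also by (C1), the regions $|y|\leq\delta n^{1/\alpha}$
and $|y|\geq n^{1/\alpha}/\delta$ contribute an amount that tends to $0$
with $\delta$, uniformly in $n$. So (C2) gives
$n\langle f\rangle_n\to\int f\,d\nu_\omega$ a.s. By \eqref{as} and
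dominated convergence,
\begin{equation}\label{jumps}
\sum_{j<\lfloor nt\rfloor}\langle f\rangle_n(\bar\omega_j)
\longrightarrow t\int f\,d\nu\qquad\mathbf Q\text{-a.s.}
\end{equation}
The measure $\nu$ is homogeneous of degree $-\alpha$. By (C1) it has a
density between $\Lambda^{-1}|y|^{-d-\alpha}$ and
$\Lambda|y|^{-d-\alpha}$.

Again by (C1),
\[
|\langle\chi\rangle_n|\leq\epsilon_n:=C(n^{-1/\alpha}+n^{-1}\log n).
\]
Since $n\epsilon_n^2\to0$, \eqref{jumps} gives the convergence of both
$\mathsf N^n_t(f)$ and $\mathsf C^n_t$.

It remains to treat the drift. Choose $\gamma$ with
$1/2<\gamma<\min\{1,1/\alpha\}$, so that $\epsilon_nn^\gamma\to0$. Apply
\eqref{as} to the coordinates of $\langle\chi\rangle_n/\epsilon_n$. This
shows that, $\mathbf Q$-a.s.\ and locally uniformly in $t$,
\[
\mathsf B^n_t-t\Big(n\int\langle\chi\rangle_n\,dQ-n^{1-1/\alpha}v_n\Big)
\longrightarrow0 .
\]
By (C1), (C2) and the definition of $v_n$, the expression in parentheses
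converges to
\[
\mathsf b:=\int\big(\chi(y)-y\,\iota(y)\big)\,\nu(dy),
\]
where $\iota=0$ for $\alpha<1$, $\iota=1_{\{|y|\leq1\}}$ for $\alpha=1$,
and $\iota=1$ for $\alpha>1$.

We have used only countably many almost sure statements, and $Q$ is
equivalent to $\PP$. So for $\PP$-a.e.\ $\omega$ they all hold
$P^0_\omega$-a.s. The limit is the $\alpha$-stable L\'evy process with
triplet $(\mathsf b,0,\nu)$ relative to $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $\alpha<2\leq2d/3$, and
$\nu_\omega(dy)=\varepsilon c_\mu|y|^{-d-\alpha}dy$ does not depend on
$\omega$. This measure is symmetric, so $\mathsf b=0$. If $\alpha=1$,
then $v_n$ is constant for large $n$, because $\mu$ is symmetric and
$p_0$ has bounded support. The claim now follows from Theorem \ref{tm2}.
\end{proof}

\begin{remark}
The assumption $\alpha<2d/3$ enters only through the first inequality in
\eqref{scales}. For $d\geq3$ it excludes no stable index. For $d=2$ our
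theorems cover $\alpha<4/3$, and for $d=1$ they cover $\alpha<2/3$. We
do not prove a limit theorem in the remaining part of Fogedby's range
$d>2\alpha-2$, and we do not claim that the threshold $2d/3$ is sharp.
\end{remark}

\section{Finite variance case}

When $d\geq4$, the condition $\alpha<2d/3$ also allows jumps of finite
variance. In this case the drift contributes to the limit, and (C2) is
not needed.

\begin{theorem}\label{tm3}
Assume \emph{(C1)} and $2<\alpha<2d/3$. Then there is a positive
definite matrix $\Sigma$ such that, for $\PP$-a.e.\ $\omega$, the
processes $\{n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)\}_{t\geq0}$ converge in
distribution under $P^0_\omega$ to a Brownian motion with covariance
$\Sigma$.
\end{theorem}

\begin{proof}
We use the resolvent method of Maxwell and Woodroofe \cite{MW}, which
was adapted to random environments in \cite{RS}. Apply the results of
Section 4 to the coordinates of $g:=b-v$, which belong to $\mathcal G$
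up to a constant factor. By Proposition \ref{fluct} and Lemma
\ref{gain},
\[
\|u_n\|_{Q,p}\leq C_pn^{1/2-s/2}\qquad\text{for all }p .
\]
Put $\Delta_j:=X_{j+1}-X_j$ and
$\xi_n(\omega,y):=u_n(\theta_y\omega)-\Pi u_n(\omega)$. Norms of $\xi_n$
below are those of $\xi_n(\bar\omega_0,\Delta_0)$.

Let $w:=u_n-u_{2n}$. By \eqref{res},
$\|w-\Pi w\|_{Q,2}\leq Cn^{-1/2-s/2}$. Hence
\[
\|\xi_n-\xi_{2n}\|_{Q,2}^2=\|w\|_{Q,2}^2-\|\Pi w\|_{Q,2}^2
\leq2\|w\|_{Q,2}\|w-\Pi w\|_{Q,2}\leq Cn^{-s}.
\]
Also $\|\xi_n-\xi_{2n}\|_{Q,4}\leq Cn^{1/2}$. By interpolation there is
$p>2$ such that $\|\xi_n-\xi_{2n}\|_{Q,p}\leq Cn^{-s/4}$. So $\xi_n$
converges along the powers of $2$ to a limit $\xi$. It satisfies
$\|\xi-\xi_n\|_{Q,p}\leq Cn^{-s/4}$ and
$\sum_y\omega_0(y)\xi(\omega,y)=0$.

Put $R_k:=S_k-\sum_{j<k}\xi(\bar\omega_j,\Delta_j)$. By \eqref{res},
\[
R_n=\sum_{j<n}(\xi_n-\xi)(\bar\omega_j,\Delta_j)
+u_n(\bar\omega_0)-u_n(\bar\omega_n)+\frac1n\sum_{j<n}\Pi u_n(\bar\omega_j).
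\]
When $n$ is a power of $2$, Burkholder's inequality gives
$\|R_n\|_{Q,p}\leq Cn^{1/2-s/4}$. The increments of $\{R_k\}$ are
stationary. Using the binary expansion of $k$, we therefore get
\[
\Big\|\max_{k\leq2^J}|R_k|\Big\|_{Q,p}
\leq\sum_{i=0}^J2^{(J-i)/p}\|R_{2^i}\|_{Q,p}\leq C(J+1)2^{\kappa J},
\]
where $\kappa:=\max\{1/p,\,1/2-s/4\}<1/2$. By the Borel--Cantelli lemma,
$\max_{k\leq n}|R_k|=o(\sqrt n)$ $\mathbf Q$-a.s.

We now have
\[
X_k-kv=\sum_{j<k}M(\bar\omega_j,\Delta_j)+R_k,\qquad
M(\omega,y):=y-b(\omega)+\xi(\omega,y).
\]
For a.e.\ $\omega$, the sum is a square integrable martingale under
$P^0_\omega$. By the ergodic theorem, the averages of its conditional
covariances converge a.s.\ to
\[
\Sigma:=\int\sum_y\omega_0(y)\,M(\omega,y)\otimes M(\omega,y)\,Q(d\omega),
\]
and the conditional Lindeberg condition holds a.s. Under these two
conditions, the martingale invariance principle
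\cite[Theorem VIII.3.33]{JS} gives the stated convergence.

Finally, suppose that $\ell\cdot\Sigma\ell=0$ for some $\ell\in\R^d$. By
(C1), $\ell\cdot M(\omega,y)=0$ for all $y$ and a.e.\ $\omega$. Hence
\[
\ell\cdot y+\ell\cdot\big(\xi(\omega,y)-\xi(\omega,0)\big)=0 .
\]
For fixed $y$, the difference $\xi(\omega,y)-\xi(\omega,0)$ is the limit
in $L^2(Q)$ of $u_n(\theta_y\omega)-u_n(\omega)$ along the powers of
$2$. By \eqref{change} it is also the limit in $L^1(\PP)$, so its
$\PP$-mean is zero. Thus $\ell\cdot y=0$ for all $y\in\ZZ^d$, and
$\ell=0$.
\end{proof}

\end{document}
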